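\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\dv}{\mathbf{d}}
\newcommand{\act}{\mathbf{act}}
\newcommand{\Red}{\mathfrak{R}}
\newcommand{\Gen}{\mathcal{L}}
\newcommand{\defini}{\textbf}

\title{Sharp Growth Bounds for\\ Directed Diffusion-Limited Aggregation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

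\begin{abstract}
We prove that the planar Directed Diffusion-Limited Aggregation cluster with $n$ particles has height and width of order $\sqrt n$. The previous bounds, due to Martineau, were $O(n^{2/3})$ for the height and $\Omega(n^{1/3})$ for the width. We also prove that the infinite cluster has positive lower density, that its half-opening angle lies strictly between $0$ and $\pi/4$, and that information travels at most linearly in infinite volume. The existence of a limit shape remains open.
\end{abstract}

\section*{Introduction}

In Diffusion-Limited Aggregation (DLA), a model due to Witten and Sander \cite{WS}, random walkers come from infinity one at a time and freeze when they meet the cluster formed by their predecessors. Little has been proved about it. In the plane, Kesten \cite{Kes} showed that $n$ particles form a cluster of radius $O(n^{2/3})$, and Eberz-Wagner \cite{Ebe} that the infinite cluster has infinitely many holes. Recently, Dembo and Junge \cite{DJ} showed that the number of boundary edges is of order $n$. The growth exponent is unknown.

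More can be said when the particles travel along straight lines. Ballistic deposition is local and monotone, and it has a limit shape \cite{Sep}. Planar ballistic aggregation has growth exponent $1/2$, as Bosch and Winter \cite{BW} proved by Kesten's method.

This paper deals with Directed DLA (DDLA), where the particles perform directed random walks. On the Bethe lattice, it goes back to the physics literature \cite{BS}. The planar model was introduced by Martineau \cite{Mar}. Like DLA, it is neither local nor monotone. Adapting Kesten's argument, Martineau proved that, almost surely for $n$ large, the height $\mathfrak h_n$ and the width $\mathfrak d_n$ of the cluster after $n$ steps satisfy
\[
c\,n^{1/2}\le \mathfrak h_n\le c^{-1}n^{2/3}
\qquad\text{and}\qquad
c\,n^{1/3}\le \mathfrak d_n\le c^{-1}n^{1/2}.
\]
In continuous time, his bounds place the width between $c\sqrt t$ and $t/c$. To our knowledge, they have not been improved since. He conjectured a shape theorem, and singled out linear growth of the width as the preliminary step towards it.\footnote{See Proposition~4.1, Fact~4.5 and Section~1.4 of \cite{Mar}. We use the numbering of the arXiv version throughout.}

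Our main result, Theorem~\ref{thm:main}, closes these gaps:
\[
\mathfrak h_n\asymp\mathfrak d_n\asymp\sqrt n,
\]
and the width grows linearly in continuous time. We deduce in Theorem~\ref{thm:cone} that the half-opening angle of the infinite cluster is neither $0$ nor $\pi/4$. This had been observed on simulations in \cite{Mar}.

The other main estimate of \cite{Mar} concerns DDLA grown from an infinite interface of slope less than $1$. There, a finite perturbation spreads by time $t$ over a height $O(t\ln t)$ and a width $O(t^2\ln t)$. Theorem~\ref{thm:info} replaces both bounds by $O(t)$, for all slopes.

We do not prove the shape theorem. We do show, in Corollary~\ref{cor:shape}, that a limit shape would have positive area and would be bounded from below by two segments, as conjectured.

\medskip
Section~\ref{sec:model} presents the model and the idea of the main proof. Section~\ref{sec:info}, on the transport of information, is not used afterwards. The main theorem is proved in Section~\ref{sec:main}, and Section~\ref{sec:inf} is devoted to the infinite cluster.

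\begin{notation}
As in \cite{Mar}, ``a.s.e.'' means ``almost surely, for all sufficiently large values of $n$ (or of $t$)''. The letter $c$ denotes a positive constant that may change from line to line.
\end{notation}

\section{Presentation of the model}\label{sec:model}

\subsection{Some notation}

Let $e_1:=(1,0)$ and $e_2:=(0,1)$. The \defini{height} and the \defini{deviation} of $P=(a,b)$ are
\[
\h(P):=a+b\qquad\text{and}\qquad \dv(P):=b-a .
\]
We draw $\h$ vertically and $\dv$ horizontally, so that $e_1$ points up and left and $e_2$ up and right. For a finite non-empty $F\subset\Z^2$, we set
\[
\h(F):=\max_{P\in F}\h(P)\qquad\text{and}\qquad \dv^{\pm}(F):=\max_{P\in F}\,(\pm\dv(P)).
\]
An \defini{edge} joins a \defini{lower vertex} $Q$ to an \defini{upper vertex} $Q+e_i$. An \defini{upward path} has steps in $\{e_1,e_2\}$. We denote by $(W_n)_{n\ge0}$ the random walk started at $0$ whose steps are independent and uniform in $\{e_1,e_2\}$. The \defini{escape probability} of a site $P$ is
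\[
u_F(P):=\P[\forall n\ge0,\ P+W_n\notin F].
\]
It vanishes if $P\in F$. The \defini{activity} of $F$ is
\[
\act(F):=\sum_{Q\in F}\big(u_F(Q+e_1)+u_F(Q+e_2)\big).
\]

\subsection{The dynamics}

We recall the definition of \cite[Section~1]{Mar}. Each edge carries a Poisson clock of rate $1$, and each ring carries a copy of $W$ started from the upper vertex of the edge. All these objects are independent. When an edge rings, its upper vertex is added to the cluster if the lower vertex is in the cluster and the walk avoids the cluster. The lower vertex is then the \defini{parent} of the new site. As long as the cluster is finite, this is the Markov chain with generator
\[
\Gen f(F)=\sum_{Q\in F}\sum_{i=1}^2u_F(Q+e_i)\,\big(f(F\cup\{Q+e_i\})-f(F)\big).
\]
We write $C(t)$ for the cluster at time $t$. Unless otherwise stated, $C(0)=\{0\}$. Every site of the cluster is then joined to $0$ by its \defini{ancestral line}, which is an upward path in the cluster. A possible value of $C(t)$ is called an \defini{animal}.

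Discrete-time DDLA is the jump chain $(C_n)_{n\ge0}$ of this process, so $|C_n|=n+1$. Equivalently, particles fall from infinity along downward directed random walks, and each one that meets the cluster stops just before doing so. The \defini{infinite cluster} is $C_\infty:=\bigcup_nC_n$. The model is symmetric under the exchange of $e_1$ and $e_2$.

\subsection{Two standard estimates}

The first estimate is the first-moment bound for branching processes (see \cite{Kin}). It shows in particular that the chain does not explode. The value of the constant will matter.

\begin{lemma}\label{lem:height}
For every $t>0$, we have $\P[\h(C(t))>4.32\,t]\le e^{-t/200}$.
\end{lemma}

\begin{proof}
Let $n:=\lceil4.32\,t\rceil$. If the event holds, then along one of the $2^n$ upward paths of length $n$ from $0$, the clocks ring in order before time $t$. For a given path, the time needed for this is a sum of $n$ independent exponential variables of rate $1$. By Markov's inequality, the probability is at most $2^ne^{\theta t}(1+\theta)^{-n}$ for any $\theta>0$. Take $\theta=10/3$, and note that $4.32\ln(13/6)>3.34>10/3+1/200$.
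\end{proof}

The second one is a continuous-time form of Freedman's inequality \cite{Fre}.

\begin{lemma}\label{lem:conc}
Let $f$ be a function on animals whose increment under any transition of the chain lies in $[0,J]$. For $\eta\in(0,1)$ and $y>0$,
\[
\P\Big[f(C(t))-f(C(0))\le(1-\eta)y\ \text{ and }\int_0^t\Gen f(C(s))\,ds\ge y\Big]\le e^{-\eta^2y/(2J)} .
\]
\end{lemma}

\begin{proof}
By scaling, assume that $J=1$. Since $1-e^{-\eta x}\ge(1-e^{-\eta})x$ for $x\in[0,1]$, the process
\[
\exp\Big(-\eta\big(f(C(t))-f(C(0))\big)+(1-e^{-\eta})\int_0^t\Gen f(C(s))\,ds\Big)
\]
is a non-negative local supermartingale started at $1$. Conclude with Markov's inequality and $1-e^{-\eta}\ge\eta-\eta^2/2$.
\end{proof}

\subsection{Some heuristics}

This subsection is informal and is not used in the proofs.

An animal of height $r$ and width $\sqrt r$ has activity of order $\sqrt r$ only. This is why Kesten's method, which relies on a bound valid for all animals, stops at the exponent $2/3$. To go further, one has to show that the dynamics does not produce such needles.

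Enclose the cluster in a half-plane $\{\dv+\varepsilon\h\le M\}$, with $M$ minimal and $\varepsilon$ small. A walk drifts away from this half-plane at speed $\varepsilon$, so $M$ increases at a rate at least of order $\varepsilon$, whatever the cluster looks like. Vertical growth alone explains a rate of at most $4.32\,\varepsilon$. Any larger rate forces the width to grow linearly.

The site that realises the maximum turns out to give a rate of about $4\varepsilon$, which is not enough. We therefore also follow the site that comes second. If it is close behind the leader, it gives another way to advance. If it is far behind, the leader is more exposed. A weighted average of the two positions advances at a rate of at least about $4.5\,\varepsilon$.

\section{Transport of information}\label{sec:info}

In this section, the initial cluster $C$ may be infinite. We only assume that, for some $\alpha,K\ge0$,
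\begin{equation}\label{eq:V}
C\subset V:=\{P\in\Z^2:\ |\h(P)|\le\alpha|\dv(P)|+K\}.
\end{equation}
This covers all the clusters from which DDLA is constructed in \cite[Section~2]{Mar}.

Let $F\subset\Z^2$ be finite. We recall the \defini{red area} $\Red_t$ of \cite[Section~3]{Mar}, which records where information about $F$ may be available. Initially, $F$ is red and $C\setminus F$ is black. Suppose that an edge rings, that its lower vertex is coloured, and that the walk avoids the black sites. Then the upper vertex becomes red if the lower vertex is red or the walk meets a red site. Otherwise, it becomes black.

\begin{theorem}\label{thm:info}
For every $\alpha\ge0$, there is a constant $c_0$ with the following property. Let $C$ satisfy \eqref{eq:V} and let $F$ be finite. Run the DDLAs started from the sets $C\Delta G$, $G\subset F$, with the same clocks and walks. These processes and the red area are almost surely well defined. Moreover, a.s.e., the ball $\{\|P\|_1\le c_0t\}$ contains $\Red_t$ and all the sites at which two of these processes differ at time $t$. For fixed $t$, this fails with probability $O(e^{-t})$.
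\end{theorem}

\begin{proof}
Increasing $K$, we assume that $F\subset V$.

\subsubsection*{Step 1: Chains}

A \defini{chain} before time $t$ consists of sites $P_0,\dots,P_n$, with $n\ge0$, and of rings at times $t_1<\dots<t_n\le t$, subject to the following conditions. The $j$-th ring occurs on an edge with upper vertex $P_j$, and $P_{j-1}$ is either the lower vertex of this edge or a site of the attached walk. We then write $P_0\leadsto_tP_n$. If $P_{j-1}$ is always the lower vertex, we speak of a \defini{growth chain}. Let $V_t$ be the set of the endpoints of the growth chains before time $t$ that start in $V$.

The expected number of growth chains of length $n$ before time $t$ that end at a given site is $(2t)^n/n!$. One step changes $|\h|-\alpha|\dv|$ by at most $\alpha+1$, and $\sum_{n\ge r}(2t)^n/n!\le e^{2et-r}$. Hence
\begin{equation}\label{eq:growth}
\P[P\in V_t]\le\exp\Big(2et-\frac{|\h(P)|-\alpha|\dv(P)|-K}{\alpha+1}\Big).
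\end{equation}

For general chains, set $\mu(v):=\mathbf 1_{v\in\{e_1,e_2\}}+2\sum_{m\ge0}\P[W_m=-v]$. The expected number of chains of length $n$ from $Q$ to $P$ before time $t$ is at most $\mu^{*n}(P-Q)\,t^n/n!$. Let $\theta:=(\alpha+1)^{-2}$ and $\varphi:=\theta\,(\h\pm(\alpha+1)\dv)$. Then
\[
\E[e^{-\varphi(W_1)}]=e^{-\theta}\cosh((\alpha+1)\theta)\le e^{-\theta/2}<1,
\]
so $\Lambda:=\sum_v\mu(v)e^{\varphi(v)}$ is finite. It does not depend on the sign in $\varphi$. Summing over $n$ and choosing the better sign, we get
\begin{equation}\label{eq:chain}
\P[Q\leadsto_tP]\le\exp\big(\Lambda t-\theta\,\h(P-Q)-\theta(\alpha+1)|\dv(P-Q)|\big).
\end{equation}

Set $X:=(\alpha+1)|\dv(P)|-|\h(P)|$ and $Y:=|\h(P)|-\alpha|\dv(P)|$. Since $X+Y=|\dv(P)|$ and $\alpha X+(\alpha+1)Y=|\h(P)|$, we have
\[
\max(X,Y)\ge\frac{\|P\|_1}{2\alpha+2}.
\]
Use \eqref{eq:chain} if $X\ge Y$ and \eqref{eq:growth} otherwise. For every fixed site $Q$, this gives
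\begin{equation}\label{eq:both}
\P\big[P\in V_t\text{ and }(Q\leadsto_tP\text{ or }P\leadsto_tQ)\big]\le A\,e^{\Lambda't-c'\|P\|_1},
\end{equation}
where $\Lambda':=\max(\Lambda,2e)$ and $c':=\theta/(2\alpha+2)$, and where $A$ depends only on $(Q,K,\alpha)$.

\subsubsection*{Step 2: Construction}

By \eqref{eq:both}, almost surely, the set $\{P\in V_t:P\leadsto_tQ\}$ is finite for all $Q$ and $t$. Almost surely, no growth chain can be continued backwards in time for ever, because $(2t)^n/n!\to0$. Tracing parents back, we see that any process that starts inside $V$ and obeys the DDLA rule or the colouring rule lies in $V_t$ at time $t$.

The effect of a ring depends only on the state, just before it, of the lower vertex and of the sites of the walk. Sites outside $V_t$ are vacant up to time $t$. The state of $Q$ at time $t$ is therefore given by a recursion over finitely many rings, namely those that belong to a chain in $V_t$ ending at $Q$. This defines all the processes, and does so uniquely.

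\subsubsection*{Step 3: Linear bound}

Let $I_t:=\{P\in V_t:\exists Q\in F,\ Q\leadsto_tP\}$. A site outside $F$ becomes red at a ring whose lower vertex or walk contains a site that was already red. Likewise, two DDLAs start to differ at a site outside $F$ only at a ring whose lower vertex or walk contains a site where they already differed. Tracing back in this way produces a chain in $V_t$. By Step~2 the tracing stops, and it can only stop in $F$. So $I_t$ contains $\Red_t$ and all the differences at time $t$.

Summing \eqref{eq:both} over $Q\in F$ and $\|P\|_1>c_1t$, with $c_1:=2(\Lambda'+1)/c'$, we obtain
\[
\P\big[I_t\not\subset\{\|P\|_1\le c_1t\}\big]=O(e^{-t}).
\]
As $I_t$ increases with $t$, the Borel--Cantelli Lemma at integer times concludes the proof with $c_0:=2c_1$.
\end{proof}

\section{Sharp bounds on the height and width}\label{sec:main}

From now on, the initial cluster is $\{0\}$.

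\begin{theorem}\label{thm:main}
Almost surely, eventually, for both choices of the sign,
\begin{equation}\label{eq:disc}
10^{-6}\sqrt n\ \le\ \dv^\pm(C_n)\ \le\ \h(C_n)\ \le\ 2000\sqrt n
\end{equation}
and
\begin{equation}\label{eq:cont}
10^{-5}t\le\dv^\pm(C(t))\le\h(C(t))\le5t,\qquad 10^{-6}t^2\le|C(t)|\le10\,t^2 .
\end{equation}
Moreover, for some $c>0$ and all large $n$ and $t$, \eqref{eq:disc} fails with probability at most $e^{-c\sqrt n}$ and \eqref{eq:cont} with probability at most $e^{-ct}$.
\end{theorem}

We have not tried to optimise the constants. The proof has four steps.
\begin{enumerate}
\item We estimate the probability that a walk avoids an almost vertical half-plane.
\item We deduce that a functional of two extreme sites of the cluster has a large drift.
\item Comparing this drift with Lemma~\ref{lem:height}, we get linear lateral growth.
\item We convert width into mass.
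\end{enumerate}

\subsubsection*{Step 1: Avoiding a half-plane}

Fix $k:=2000$ and consider the linear form
\begin{equation}\label{eq:ell}
\ell(a,b):=kb-(k-1)a,\qquad\text{that is,}\qquad \ell=\big(k-\tfrac12\big)\dv+\tfrac12\h .
\end{equation}
The walk $S_n:=\ell(W_n)$ has steps $k$ and $-(k-1)$, and drift $1/2$. For $r\in\Z$, let
\[
q(r):=\P[\forall n\ge0,\ r+S_n>0],\qquad\text{and let}\qquad p:=q(k).
\]
The function $q$ is non-decreasing and vanishes for $r\le0$. It is positive for $r\ge1$ because the drift is positive.

\begin{lemma}\label{lem:q}
We have $q(1)\ge p/2$, $\ q(2k)\ge4p/3$ and $kp\ge1.95$.
\end{lemma}

\begin{proof}
Conditioning on the first step gives
\[
q(1)=\tfrac12q(k+1)\qquad\text{and}\qquad p=\tfrac12q(2k)+\tfrac12q(1).
\]
Since $p\le q(k+1)\le q(2k)$, the first two inequalities follow.

For the third one, let $\tau:=\min\{n\ge1:S_n>0\}$. We use the classical duality of ladder epochs \cite[Chapter~XII]{Fel2}. Reversing the first $n$ steps shows that $\P[\tau>n]=\P[S_n=\min_{j\le n}S_j]$. Thus $\E[\tau]$ is the expected number of times $n\ge0$ at which $S_n=\min_{j\le n}S_j$. By the Markov property, this number is geometric with parameter $\P[\forall n\ge1,\ S_n>0]=p/2$. So $\E[\tau]=2/p$, and Wald's identity yields
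\[
\E[S_\tau]=1/p .
\]

We always have $S_\tau\le k$. Let $2\nu$ be the first return time to $0$ of the simple random walk $\dv(W_n)$. By symmetry, $\nu$ is independent of the first step. Suppose that this step is $e_1$. By \eqref{eq:ell}, $S_{2\nu}=\nu>0$, so $\tau\le2\nu$. Hence $\dv(W_\tau)\le0$, and \eqref{eq:ell} gives $S_\tau\le\tau/2\le\nu$. Therefore
\[
\E[S_\tau]\le\tfrac12k+\tfrac12\E[\min(\nu,k)].
\]
Now $\P[\nu>j]=\binom{2j}{j}4^{-j}$ (see \cite[Chapter~III]{Fel1}), so
\[
\E[\min(\nu,k)]=\sum_{j=0}^{k-1}\binom{2j}{j}4^{-j}=2k\binom{2k}{k}4^{-k}\le\frac{2k}{\sqrt{\pi k}} .
\]
We conclude that $1/(kp)\le\frac12+(\pi k)^{-1/2}<0.5127<1/1.95$.
\end{proof}

\subsubsection*{Step 2: The two leaders}

Let $F$ be an animal. List the values of $\ell$ on $F$ in non-increasing order, with multiplicity. Let $M_1(F)$ be the first value. Let $M_2(F)$ be the larger of the second value and $M_1(F)-k$, with $M_2:=M_1-k$ if $|F|=1$. We set
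\[
\Phi(F):=\tfrac34M_1(F)+\tfrac14M_2(F)\ \le\ M_1(F).
\]

\begin{lemma}\label{lem:drift}
Every transition of the chain increases $\Phi$ by an amount in $[0,k]$. For every animal $F$,
\[
\Gen\Phi(F)\ge\tfrac98\,kp>2.193 .
\]
\end{lemma}

\begin{proof}
Write $M_i:=M_i(F)$ and $s:=M_1-M_2\in[0,k]$. Adding a site cannot decrease $M_1$ or $M_2$. The new site satisfies $\ell\le M_1+k$, so the new values of $M_1$ and $M_2$ are at most $M_1+k$ and $M_1$ respectively. This proves the first assertion. In particular, we may bound $\Gen\Phi$ from below by keeping only some transitions.

A walk that stays in $\{\ell>M_1\}$ avoids $F$. Hence, for every site $P$,
\begin{equation}\label{eq:uq}
u_F(P)\ge q(\ell(P)-M_1).
\end{equation}
Pick $P_1\in F$ with $\ell(P_1)=M_1$. Adding $P_1+e_2$ turns $(M_1,M_2)$ into $(M_1+k,M_1)$, so it increases $\Phi$ by $(3k+s)/4$.

\emph{Suppose that $s=k$.} All the sites of $F\setminus\{P_1\}$ satisfy $\ell\le M_1-k$. An upward walk from $P_1+e_2$ cannot visit $P_1$, so it avoids $F$ if it stays in $\{\ell>M_1-k\}$. Thus $u_F(P_1+e_2)\ge q(2k)\ge4p/3$, and $\Gen\Phi(F)\ge\frac43kp$.

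\emph{Suppose that $s<k$.} There is a site $P_2\in F\setminus\{P_1\}$ with $\ell(P_2)=M_2$. The site $P_2+e_2$ differs from $P_1+e_2$ and satisfies $\ell(P_2+e_2)=M_1+k-s\ge M_1+1$. Adding it turns $(M_1,M_2)$ into $(M_1+k-s,M_1)$, so it increases $\Phi$ by $(3k-2s)/4$. By \eqref{eq:uq} and Lemma~\ref{lem:q}, we have $u_F(P_1+e_2)\ge p$ and $u_F(P_2+e_2)\ge q(1)\ge p/2$. Hence
\[
\Gen\Phi(F)\ge p\cdot\frac{3k+s}4+\frac p2\cdot\frac{3k-2s}4=\frac98\,kp .
\]
Finally, $\frac98\times1.95>2.193$.
\end{proof}

\subsubsection*{Step 3: Linear lateral growth}

Set $\kappa:=1.5\times10^{-5}$.

\begin{lemma}\label{lem:lateral}
For some $c>0$ and all large $t$, we have $\P[\dv^\pm(C(t))<\kappa t]\le e^{-ct}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:conc} to $\Phi$, with $J=k$, $y=2.193\,t$ and $\eta=10^{-3}$. Since $\Phi(\{0\})=-k/4$, Lemma~\ref{lem:drift} shows that for large $t$, outside an event of probability $e^{-ct}$,
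\[
M_1(C(t))\ge\Phi(C(t))\ge2.19\,t .
\]
By Lemma~\ref{lem:height}, we may also assume that $\h(C(t))\le4.32\,t$. By \eqref{eq:ell}, a site $P\in C(t)$ that maximises $\ell$ then satisfies
\[
\big(k-\tfrac12\big)\dv(P)=\ell(P)-\tfrac12\h(P)\ge(2.19-2.16)\,t .
\]
Hence $\dv^+(C(t))\ge0.03\,t/k=\kappa t$. The bound on $\dv^-$ follows by symmetry.
\end{proof}

\subsubsection*{Step 4: From width to mass}

The next lemma is an explicit version of one half of \cite[Lemma~4.2]{Mar}.

\begin{lemma}\label{lem:act}
Every animal $F$ satisfies $\act(F)\ge2+\dv^+(F)+\dv^-(F)$.
\end{lemma}

\begin{proof}
Fix $n>\h(F)$. Consider an upward path that starts at a site of $F$, avoids $F$ afterwards and ends at height $n$. If it has $m$ steps, it contributes $2^{1-m}$ to $\act(F)$. Its reversal is a downward path stopped at its first visit to $F$, and has probability $2^{-m}$. Therefore
\[
\act(F)=2\sum_{P:\,\h(P)=n}\P[\exists m,\ P-W_m\in F]=2\,\E\,|\pi(F)|,
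\]
where $\pi(Q):=Q+W_{n-\h(Q)}$. The images under $\pi$ of two adjacent sites of $F$ are equal, or consecutive on the line $\{\h=n\}$. As $F$ is connected, $\pi(F)$ is an interval of this line. So for all $Q,Q'\in F$,
\[
|\pi(F)|\ge1+\tfrac12\big(\dv(\pi(Q))-\dv(\pi(Q'))\big).
\]
Choose $Q$ rightmost and $Q'$ leftmost in $F$, and use $\E[\dv(\pi(Q))]=\dv(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\dv^\pm(C(t/2))\ge\kappa t/2$ for both signs, Lemma~\ref{lem:act} gives $\int_0^t\act(C(s))\,ds\ge\kappa t^2/2$. Apply Lemma~\ref{lem:conc} to $f(F)=|F|$, for which $\Gen f=\act$, with $y=\kappa t^2/2$ and $\eta=1/15$. Together with Lemmas~\ref{lem:height} and~\ref{lem:lateral}, it shows that for large $t$, outside an event of probability $e^{-ct}$,
\begin{equation}\label{eq:sharp}
\dv^\pm(C(t))\ge\kappa t,\qquad\h(C(t))\le4.32\,t,\qquad|C(t)|\ge7\times10^{-6}\,t^2 .
\end{equation}
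The cluster lies in $\Z_+^2$, so $\dv^\pm(C(t))\le\h(C(t))$ and $|C(t)|\le\frac12(\h(C(t))+2)^2$. Thus \eqref{eq:sharp} implies \eqref{eq:cont} for large $t$, with room to spare in the constants. The Borel--Cantelli Lemma at integer times and the monotonicity of $t\mapsto C(t)$ show that \eqref{eq:cont} holds a.s.e.

Now let $t_1:=\sqrt n/4$ and $t_2:=400\sqrt n$. If $n$ is large and \eqref{eq:sharp} holds at $t_1$ and at $t_2$, then
\[
|C(t_1)|\le10\,t_1^2\le n+1\le1.12\,n\le|C(t_2)| .
\]
Hence $C(t_1)\subset C_n\subset C(t_2)$, which gives \eqref{eq:disc}. The failure probability is at most $e^{-c\sqrt n}$, which is summable.
\end{proof}

\section{The infinite cluster}\label{sec:inf}

The slopes of the two sides of the infinite cluster are measured by
\[
\rho^\pm:=\limsup_{P\in C_\infty,\ \h(P)\to\infty}\ \frac{\pm\dv(P)}{\h(P)}\,.
\]
A slope equal to $1$ corresponds to an angle of $\pi/4$ with the vertical.

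\begin{theorem}\label{thm:cone}
There is a constant $\delta>0$ such that, almost surely,
\[
\liminf_{r\to\infty}\frac{|\{P\in C_\infty:\h(P)\le r\}|}{r^2}\ge\delta
\qquad\text{and}\qquad
\delta\le\rho^\pm\le1-\delta .
\]
\end{theorem}

\begin{remark}
Question~5.5 of \cite{Mar} asks for which $b$ the cone $\{\h\ge b|\dv|\}$ almost surely contains all but finitely many sites of $C_\infty$. This is trivial for $b\le1$. By Theorem~\ref{thm:cone}, it holds for some $b>1$ and fails for large $b$. The theorem also strengthens \cite[Corollary~5.3]{Mar}, which states that each line $\Z\times\{n\}$ contains finitely many sites of $C_\infty$.
\end{remark}

The lower bounds will follow directly from Theorem~\ref{thm:main}. For the upper bound, we show that the sides of the cluster are built in linear time, whereas an almost straight path cannot be built that fast.

\begin{definition}
A site $P$ added at time $t>0$ is a \defini{record} if $\dv(P)>\dv(Q)$ for all $Q\in C(t-)$ such that $\h(Q)\le\h(P)$.
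\end{definition}

Every $Q\in C_\infty$ with $\dv(Q)>0$ is \defini{dominated} by a record, meaning that some record $P$ satisfies $\dv(P)\ge\dv(Q)$ and $\h(P)\le\h(Q)$. Indeed, the first site added that satisfies these two inequalities is a record.

\begin{lemma}\label{lem:record}
Almost surely, all but finitely many records $P$ satisfy
\[
\dv(P)\ge\dv^+(C(t))-5\sqrt{t\ln t},
\]
where $t$ is the time at which $P$ is added.
\end{lemma}

\begin{proof}
Let $t\ge2$ and $r:=5\sqrt{t\ln t}$. Suppose that the cluster just before time $t$ is an animal $F$ with $\h(F)\le5t$, and let $Q$ be a rightmost site of $F$. Let $P$ be a site that would be a record if it were added, and such that $\dv(P)<\dv(Q)-r$. Then $\h(P)<\h(Q)$, and at height $\h(P)$ the ancestral line of $Q$ is strictly to the left of $P$.

Two upward paths cannot change sides without meeting. A walk from $P$ that avoids $F$ is therefore to the right of $Q$ when it reaches height $\h(Q)$. By Hoeffding's inequality,
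\[
u_F(P)\le e^{-r^2/(10t)}=t^{-5/2}.
\]
At each height, at most one edge can create a record: the step $e_2$ from the rightmost site of the level below. So such sites $P$ are added at total rate at most $5t^{-3/2}$. This is integrable, so almost surely only finitely many of them are added at times $t$ when $\h(C(t-))\le5t$. By Theorem~\ref{thm:main}, this last condition holds a.s.e.
\end{proof}

The next lemma says that, whatever the surrounding cluster, a given edge has a fair chance of being delayed for a very long time. The mechanism is that the neighbouring row overtakes the edge and screens it, as in \cite[Proposition~5.2]{Mar}.

\begin{lemma}\label{lem:edge}
Start DDLA from any finite set containing $Q$, and let $Q'\in\{Q+e_1,Q+e_2\}$. Let $\sigma$ be the time at which $Q'$ is added with parent $Q$, with $\sigma:=\infty$ if this never happens. For every integer $m\ge1$, setting $\theta:=2^{1-m}$, we have
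\[
\E[e^{-\theta\sigma}]\le1-\tfrac12e^{-5\sqrt m}.
\]
\end{lemma}

\begin{proof}
By symmetry, let $Q'=Q+e_2$. For $j\ge0$, set $R_j:=Q+e_1+je_2$. For a finite set $F\ni Q$, define
\[
\psi(F):=\prod_{0\le i\le m,\ R_i\notin F}\big(1+2m\,2^{-i}\big)^{-1}.
\]
This function is non-decreasing, so $\Gen\psi\ge0$. Since $\ln(1+x)\le\sqrt x$, we have $e^{-5\sqrt m}\le\psi\le1$. We claim that
\begin{equation}\label{eq:psi}
u_F(Q')\ge\theta\quad\Longrightarrow\quad\Gen\psi(F)\ge u_F(Q')\,\psi(F).
\end{equation}

The first step $e_1$ of a walk from $Q'$ lands at $R_j$ with probability $2^{-j}$, for $j\ge1$. Hence $u_F(Q')\le\sum_{j\ge1}2^{-j}u_F(R_j)$. The terms with $j>m$ add up to at most $\theta/2$. So if $u_F(Q')\ge\theta$, some $j\in\{1,\dots,m\}$ satisfies
\[
2^{-j}u_F(R_j)\ge u_F(Q')/(2m).
\]
In particular, $R_j\notin F$. Let $i\ge0$ be minimal such that none of $R_i,\dots,R_j$ is in $F$. Then $R_i$ has a lower neighbour in $F$, namely $Q$ if $i=0$ and $R_{i-1}$ otherwise. It is thus added at rate at least
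\[
u_F(R_i)\ge2^{i-j}u_F(R_j)\ge2^iu_F(Q')/(2m).
\]
Adding it increases $\psi$ by $2m\,2^{-i}\psi(F)$. This proves \eqref{eq:psi}.

Set $X_t:=e^{-\theta t}\big(1-\frac12\psi(C(t))\big)$ for $t<\sigma$, and $X_t:=e^{-\theta\sigma}$ for $t\ge\sigma$. Adding $Q'$ does not change $\psi$. Before $\sigma$, when the cluster is $F$, the drift of $X$ is therefore $e^{-\theta t}$ times
\[
-\theta\big(1-\tfrac12\psi(F)\big)+\tfrac12u_F(Q')\psi(F)-\tfrac12\Gen\psi(F).
\]
If $u_F(Q')\ge\theta$, this is non-positive by \eqref{eq:psi}. Otherwise, it is at most $-\theta+\theta\psi(F)\le0$. So $X$ is a bounded supermartingale. It converges to $e^{-\theta\sigma}$, and $X_0\le1-\frac12e^{-5\sqrt m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
By \eqref{eq:cont}, a.s.e., the cluster $C(r/5)$ has height at most $r$ and contains at least $10^{-6}r^2/25$ sites. This is the density bound. Also by \eqref{eq:cont}, we have $\rho^\pm\ge2\times10^{-6}$. By symmetry, it remains to bound $\rho^+$ from above.

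Let $T:=2\times10^5$. By Lemma~\ref{lem:record} and \eqref{eq:cont}, all but finitely many records $P$ are added by time $T\dv(P)\le T\h(P)$.

Fix an upward path of length $n$ from $0$. Say that it is \defini{fast} if its endpoint is added by time $Tn$ and has this path as its ancestral line. Apply Lemma~\ref{lem:edge} to the successive edges of the path, using the strong Markov property. By Markov's inequality, the path is fast with probability at most
\[
e^{\theta Tn}\big(1-\tfrac12e^{-5\sqrt m}\big)^n\le e^{-\gamma n},\qquad\text{where }\gamma:=\tfrac12e^{-5\sqrt m}-2^{1-m}T .
\]
Choose $m$ so large that $\gamma>0$. Then choose $\varepsilon\in(0,1/2)$ so small that, for every $n$, at most $e^{\gamma n/2}$ upward paths of length $n$ from $0$ have at most $\varepsilon n$ steps $e_1$. By the Borel--Cantelli Lemma, almost surely, only finitely many such paths are fast. Consequently, only finitely many records satisfy $\dv\ge(1-2\varepsilon)\h$.

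If $Q\in C_\infty\setminus\{0\}$ satisfies this inequality, then so does any record that dominates it. Hence $\dv(Q)$ is bounded over all such $Q$, and so is $\h(Q)$. Thus $\rho^+\le1-2\varepsilon$.
\end{proof}

The conjecture of \cite[Section~1.4]{Mar} states that $C(t)/t$ converges to a convex compact set of non-empty interior, bounded by two segments and by the graph of a concave function. We can now confirm the description of the lower boundary, assuming convergence.

\begin{coro}\label{cor:shape}
Almost surely, the following holds. Suppose that $C(t)/t$ converges to a compact set $D\subset\R^2$ for the Hausdorff metric. Let $A^+$ be the lowest of the rightmost points of $D$, and $A^-$ the lowest of its leftmost points. Then $D$ has positive area, contains the segments $[0,A^+]$ and $[0,A^-]$, and lies in the sector that they span. Each segment makes an angle in $(0,\pi/4)$ with the vertical. In particular, if $D$ is convex, it has non-empty interior.
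\end{coro}

\begin{proof}
Centre a unit square at each site of $C(t)$ and rescale by $1/t$. By \eqref{eq:cont}, the resulting set eventually has area at least $10^{-6}$. It eventually lies in any given neighbourhood of $D$, so $D$ has area at least $10^{-6}$. For $s\in(0,1)$, the inclusion $C(st)\subset C(t)$ gives $sD\subset D$. Hence $D$ contains both segments.

By \eqref{eq:cont}, $\h(A^+)\ge\dv(A^+)>0$. Consider records $P$ added at times $t\to\infty$. By Lemma~\ref{lem:record}, every limit point of $P/t$ is a rightmost point of $D$, and so has height at least $\h(A^+)$. Thus $\limsup\dv(P)/\h(P)\le\dv(A^+)/\h(A^+)$ along records. By domination, $\rho^+\le\dv(A^+)/\h(A^+)$.

Conversely, the definition of $\rho^+$ gives $\dv\le\rho^+\h$ on $D$. Hence $\rho^+=\dv(A^+)/\h(A^+)$, and $D$ lies to the left of the line through $0$ and $A^+$. The same argument applies to $A^-$, and Theorem~\ref{thm:cone} bounds the angles.
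\end{proof}

\medskip
We end with three questions that our arguments leave open. The first one is the main obstacle we see to a shape theorem: in the absence of monotonicity, we have no subadditive structure with which to identify a speed.

\begin{question}
Do $\h(C(t))/t$ and $\dv^\pm(C(t))/t$ converge almost surely?
\end{question}

\begin{question}
Are $\rho^+$ and $\rho^-$ deterministic?
\end{question}

\begin{question}
Is Theorem~\ref{thm:info} sharp, in the sense that the red area grows linearly with positive probability?
\end{question}

\begin{thebibliography}{99}
\bibitem{Fre} D.~\textsc{Freedman}, \emph{Another note on the Borel--Cantelli lemma and the strong law, with the Poisson approximation as a by-product}, Annals of Probability, vol.~1, p.~910--925, 1973.
\end{thebibliography}

\end{document}
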